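\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.12in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hs}{\mathbb H^d}
\newcommand{\Nns}{N_M^{\mathrm{ns}}}
\newcommand{\la}{\lessapprox}
\newcommand{\eps}{\varepsilon}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}

\title[Growth of nonsimple closed geodesics]{The Growth Rate of Nonsimple Closed Geodesics in Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
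We show that the nonsimple closed geodesics of a finite-volume hyperbolic $d$-manifold have exponential growth rate at most $3(d-1)/4$ if $d\ge4$, and at most $8/5$ if $d=3$. For orientable arithmetic $3$-manifolds we obtain the optimal bound $1$, which is attained whenever the manifold contains a totally geodesic surface. In every dimension there are closed examples with growth rate at least $(d-1)/2$.
\end{abstract}
\maketitle

\section{Introduction}
A primitive closed geodesic is \emph{nonsimple} if it passes twice through some point. In dimension at least three this should be a rare coincidence. The study of how rare it is grew out of A. Reid's question of whether simple closed geodesics are always infinite in number in a finite-volume hyperbolic $3$-manifold. T. Chinburg and Reid \cite{CR} give closed examples with no nonsimple closed geodesic. K. Jones and Reid \cite{JR} give examples that have nonsimple closed geodesics but no totally geodesic surface.

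Let $M=\Gamma\backslash\hs$ be a finite-volume hyperbolic manifold with $d\ge3$. Write $N_M(L)$ for the number of unoriented primitive closed geodesics of length at most $L$, and $\Nns(L)$ for the number of nonsimple ones among them. By G. Margulis \cite{Mar} and R. Gangolli--G. Warner \cite{GW}, we have $N_M(L)\asymp e^{(d-1)L}/L$ for large $L$.

\begin{theorem}\label{thm:main}
Put $\rho_3=8/5$, and $\rho_d=3(d-1)/4$ for $d\ge4$. For every finite-volume hyperbolic $d$-manifold $M$ with $d\ge3$ and every $\eps>0$,
$$
\Nns(L)\ll_{M,\eps}e^{(\rho_d+\eps)L}.
$$
Equivalently, $\Nns(L)\ll N_M(L)^{3/4+\eps}$ if $d\ge4$, and $\Nns(L)\ll N_M(L)^{4/5+\eps}$ if $d=3$.
\end{theorem}

The closest earlier result is due to X. H. Han and B. Yang \cite{HY}, who prove that $\Nns(L)\ll e^{(d-1-\delta_d)L}$ for some $\delta_d>0$. Their argument, by escape from subvarieties, yields a value of $\delta_d$ below $2^{-(d+1)^2}$. Theorem~\ref{thm:main} allows any $\delta_d<(d-1)/4$ for $d\ge4$ and any $\delta_3<2/5$. Q. Luo and V. Markovi\'c \cite{LM} prove independently of \cite{HY} that most closed geodesics of a closed hyperbolic manifold are simple, and in fact have embedded collars of polynomially small width. Earlier, S. Kuhlmann \cite{Kuh} answered Reid's question for cusped orientable $3$-manifolds.

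For arithmetic $3$-manifolds we find the optimal exponent.

\begin{theorem}\label{thm:arith}
If $M$ is an orientable arithmetic hyperbolic $3$-manifold, then for every $\eps>0$,
$$
\Nns(L)\ll_{M,\eps}e^{(1+\eps)L}.
$$
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $M=\Gamma\backslash\hs$ have finite volume, with $d\ge3$, and let $L$ be large.
\begin{enumerate}[label=(\roman*)]
\item If $M$ contains an immersed totally geodesic surface of finite area, then $\Nns(L)\gg e^L/L$.
\item If a reflection in a hyperplane normalizes $\Gamma$, then $\Nns(L)\gg e^{(d-1)L/2}/L$. Closed orientable arithmetic manifolds with this property exist in every dimension.
\end{enumerate}
\end{theorem}

Part (i) is folklore. Together with Theorem~\ref{thm:arith} it gives
$$
\lim_{L\to\infty}\frac{\log\Nns(L)}{L}=1
$$
for every orientable arithmetic $3$-manifold that contains a finite-area totally geodesic surface, for example the figure-eight knot complement. Part (ii) shows that $\rho_d$ cannot be replaced by a number below $(d-1)/2$. We expect the upper bound $(d-1)/2$ to hold for all $M$, but we prove it only in the setting of Theorem~\ref{thm:arith}.

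Here are the ideas of the proofs. As in \cite{HY}, a double point cuts a closed geodesic into two loops, represented by $h,c\in\Gamma$. The four rays leaving the double point have coplanar endpoints. We pair these endpoints by loop instead of by strand. This gives two projective lines that meet outside the Klein ball, one nearly determined by $h$ and the other by $c$. Since $\Gamma$ is discrete, the lines attached to its elements are well spaced. We count the incidences between them by adapting the high--low method of L. Guth, N. Solomon and H. Wang \cite{GSW}. When one loop is much shorter than the other, a packing argument is stronger. Cusps only contribute weights whose averages are subexponential, so no cutoff in depth is needed.

For Theorem~\ref{thm:arith}, we use the observation of \cite{CR} that crossing axes have a real cross ratio. This is a relation among the traces of $h$, $c$ and $hc$. Outside a few degenerate families, a divisibility argument shows that the first two traces leave only $O(e^{\eps L})$ choices for the third.

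Section~\ref{sec:prelim} treats the spacing of lattice elements, and Section~\ref{sec:lines} attaches lines to a double point. The incidence estimate is in Section~\ref{sec:inc}. Theorems~\ref{thm:main}, \ref{thm:arith} and \ref{thm:lower} are proved in Sections~\ref{sec:count}, \ref{sec:arith} and \ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}
Put $m=d-1\ge2$ and let $L\ge1$. Implied constants may depend on $M$ and on the constants implicit in the hypotheses. We write $X\la Y$ if $X\ll_\eps e^{\eps L}Y$ for every $\eps>0$.

Choose disjoint closed cusp neighborhoods in $M$. A \emph{horoball} will mean a component of their preimage in $\hs$, and the \emph{thick part} is the closure of the complement of the horoballs. Let $\dep(q)$ be the distance from $q$ to the thick part, and put
$$
w(q)=e^{m\dep(q)}.
$$
Thus $w=1$ if $M$ is closed. In the upper half-space,
\begin{equation}\label{eq:dist}
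\cosh d\bigl((u,y),(u',y')\bigr)=1+\frac{|u-u'|^2+(y-y')^2}{2yy'}.
\end{equation}
The stabilizer $P$ of a horoball acts cocompactly on its boundary. Normalizing the horoball to be $\{y\ge1\}$, we obtain the standard estimates
\begin{align}
\#\{f\in\Gamma:d(q,fq)\le R\}&\asymp_R w(q)&&(q\in\hs,\ R\ge1),\label{eq:short}\\
\#\{f\in P:d(q,fq)\le r\}&\ll w(q)e^{mr/2}&&(q\text{ in the horoball},\ r\ge0).\label{eq:par}
\end{align}

\begin{lemma}\label{lem:weights}
Let $z\in\hs$ and $r\ge0$. Let $S\subset B(z,r)$ have $O(1)$ points in each unit ball, and suppose that $\dep(z)+\dep(q)\le r$ for all $q\in S$. Then $\sum_{q\in S}w(q)\ll(1+r)e^{mr}$.
\end{lemma}

\begin{proof}
It suffices to bound the integral of $w$ over the points $q\in B(z,r+1)$ with $\dep(z)+\dep(q)\le r+1$. The thick part contributes $O(e^{mr})$.

Let $z'$ be a point of depth $H'$ in a horoball. By \eqref{eq:dist}, the integral of $w$ over the points of that horoball with depth at most $H$ and distance at most $R$ from $z'$ is
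$$
\ll\int_1^{e^H}(e^{R+H'}y)^{m/2}\,\frac{dy}{y}\ll e^{m(R+H+H')/2}.
$$
Taking $z'=z$ shows that a horoball containing $z$ contributes $O(e^{mr})$.

For any other horoball, at distance in $[j,j+1)$ from $z$, let $z'$ be its point nearest to $z$. Then $H'=0$, and by convexity we may take $H=R=r-j+O(1)$. The contribution is $O(e^{m(r-j)})$. There are $O(e^{mj})$ such horoballs, because they are disjoint and each contains a unit ball inside $B(z,j+3)$. Now sum over $j\le r+1$.
\end{proof}

Fix $p\in\hs$, and identify both $T^1_p\hs$ and $\partial\hs$ with the unit sphere $S^m$. For $f\in\Gamma\setminus\{1\}$, let $f_\pm\in S^m$ be the direction from $p$ to $f^{\pm1}p$. The \emph{caps at scale $1/W$} are the Voronoi cells of a maximal $1/W$-separated subset of $S^m$.

\begin{lemma}\label{lem:caps}
Let $0\le r\le L$ and $W=e^{r/2}$, and consider the nontrivial $f\in\Gamma$ with $d(p,fp)=r+O(1)$. The following hold uniformly in $p$.
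\begin{enumerate}[label=(\roman*)]
\item Let $1/W\le\theta\le1$. For caps $B,B'$ at scale $1/W$, let $\nu(B,B')$ be the number of loxodromic $f$ with $f_+\in B$, $f_-\in B'$ and $|f_+-f_-|\ll\theta$. Then
$$
\sum_B\max_{B'}\nu(B,B')\la W^m,\qquad \sum_{B,B'}\nu(B,B')^2\la\theta^mW^{2m}.
$$
\item Every parabolic $f$ satisfies $|f_+-f_-|\ll1/W$. The number of parabolic $f$ preserving a horoball that contains $p$ is $O(w(p)W^m)$. The number of other parabolic $f$ is $\la W^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q_B$ be the point at distance $r/2$ from $p$ in the direction of the center of $B$. A unit ball contains $O(1)$ of these points. If $f_+\in B$ and $f_-\in B'$, then $q_B$ and $fq_{B'}$ both lie within $O(1)$ of the midpoint of $[p,fp]$. By \eqref{eq:short}, the number of such $f$ is
\begin{equation}\label{eq:box}
O\bigl(\min\{w(q_B),w(q_{B'})\}\bigr).
\end{equation}
We also use the following remark. Suppose that $z$ and $fz$ do not lie in a common horoball and that $q$ is within $R$ of both. Then $[z,q]$ or $[q,fz]$ meets the thick part, so $\dep(z)+\dep(q)\le R$.

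For (i), call a cap \emph{active} if it contains $f_+$ for one of the elements being counted. These elements are closed under inversion, so $\nu(B,B')=0$ unless both caps are active. Fix a ball of radius $\theta$ in $S^m$, and let $z$ be the point at distance $\log(1/\theta)$ from $p$ in the direction of its center. Let $B$ be an active cap meeting this ball, with corresponding element $f$. Then $z$ is within $O(1)$ of both $[p,fp]$ and $[p,f^{-1}p]$. Hence $q_B$ is within $\log(\theta W)+O(1)$ of both $z$ and $fz$. A loxodromic element preserves no horoball, so the remark and Lemma~\ref{lem:weights} give
$$
\sum w(q_B)\la(\theta W)^m,
$$
where the sum is over the active caps meeting the ball. The sum over all active caps is therefore $\la W^m$. By \eqref{eq:box}, this proves the first bound. For the second, use $\nu(B,B')^2\ll w(q_B)w(q_{B'})$ and note that $B'$ must be within $O(\theta)$ of $B$.

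For (ii), place the fixed point of $f$ at infinity. The points $p$ and $f^{\pm1}p$ have equal heights, so $f_\pm$ are within $O(1/W)$ of the vertical direction. The first count follows from \eqref{eq:par}. The second follows from \eqref{eq:box}, the remark and Lemma~\ref{lem:weights}, with $z=p$.
\end{proof}

\section{Lines for self-intersections}\label{sec:lines}
Let $g\in\Gamma$ represent a primitive nonsimple closed geodesic of length $\ell\le L$, and let $A_g$ be its axis. As in \cite{HY}, a double point provides $x\in A_g$ and $h\in\Gamma$ with
$$
hx\in[x,gx],\qquad 0<t:=d(x,hx)\le\ell/2.
$$
Put $c=h^{-1}g$ and $s=\ell-t$. We call $(h,c,x)$ a \emph{crossing}. The pair $(h,c)$ determines the geodesic.

The stabilizer of $A_g$ is $\langle g\rangle$, which does not contain $h$. Hence the axis $A_g$ of $hc$ and the axis $h^{-1}A_g$ of $ch$ are distinct, and they meet at $x$. An element of $\Gamma$ commuting with $h$ and $c$ fixes $x$, so it is trivial. Let $v$ and $v'$ be the unit tangent vectors at $x$ of these two oriented axes. Then
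\begin{equation}\label{eq:rays}
hx=\exp(tv),\quad h^{-1}x=\exp(-tv'),\quad cx=\exp(sv'),\quad c^{-1}x=\exp(-sv).
\end{equation}
Let $\xi_1,\xi_2,\xi_3,\xi_4$ be the endpoints of the rays from $x$ in the directions $v,-v',v',-v$, and put $\vartheta=|v+v'|>0$.

We use the hyperboloid model with $p=(0,\dots,0,1)$, and its projectivization, the Klein ball in $\R\mathbb P^d$.

\begin{lemma}\label{lem:ends}
For crossings with $d(x,p)=O(1)$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item $|\xi_1-h_+|+|\xi_2-h_-|\ll e^{-t}$ and $|\xi_3-c_+|+|\xi_4-c_-|\ll e^{-s}$. Moreover, $|\xi_1-\xi_2|\asymp|\xi_3-\xi_4|\asymp\vartheta$.
\item The projective lines $\xi_1\xi_2$ and $\xi_3\xi_4$ meet in a fixed compact subset of the exterior of the closed Klein ball.
\item If a second such crossing has the same $h$ and has endpoints $\tilde\xi_i$, then
$$
|\xi_1-\tilde\xi_1|\ll e^{-t}|\xi_3-\tilde\xi_3|,\qquad|\xi_2-\tilde\xi_2|\ll e^{-t}|\xi_4-\tilde\xi_4|.
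$$
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:rays}, the point $hp$ is at distance $t+O(1)$ from $p$ and within $O(1)$ of the ray from $p$ to $\xi_1$. This bounds $|\xi_1-h_+|$, and the other three bounds are proved in the same way. The visual metrics at $x$ and $p$ are comparable, which completes (i).

The endpoints are represented by the null vectors $x+v$, $x-v'$, $x+v'$ and $x-v$. Hence both lines contain $[v+v']$. The vector $v+v'$ is tangent at $x$, and $x$ ranges over a compact set. This proves (ii).

For (iii), write $\hat\xi=(\xi,1)$, so that $|\xi-\zeta|^2=-2\langle\hat\xi,\hat\zeta\rangle$. By \eqref{eq:rays} we have $h(x+v')=e^t(x+v)$. Thus $h\hat\xi_3$ is a multiple of $\hat\xi_1$ by a factor $\asymp e^t$. The same holds for the second crossing, whose value of $t$ differs by $O(1)$. Invariance of the Lorentzian form gives the first inequality. The second follows likewise from $h^{-1}(x-v)=e^t(x-v')$.
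\end{proof}

The chords $\xi_1\xi_2$ and $\xi_3\xi_4$ may be short. We therefore need to compare distances between lines with distances between endpoints. Fix a Riemannian metric on the space of oriented projective lines.

\begin{lemma}\label{lem:chords}
Consider the pairs $(\xi,\xi')\in S^m\times S^m$ with $|\xi-\xi'|\asymp\theta$. The map sending such a pair to its oriented line is $O(1/\theta)$-Lipschitz, and so is its inverse. The pairs whose lines lie in a given ball of radius $O(1/W)$ are contained in $O(1/\theta)$ products of caps at scale $1/W$.
\end{lemma}

\begin{proof}
The midpoint $z$ and the unit direction $e$ of the chord are bi-Lipschitz coordinates on the oriented lines that meet the closed ball. The endpoints are $z\pm\varrho e$, where $\varrho=(1-|z|^2)^{1/2}\asymp\theta$. Moving the endpoints by $\delta$ moves $z$ by $O(\delta)$ and $e$ by $O(\delta/\theta)$. Moving $z$ and $e$ by $\delta$ changes $\varrho$ by $O(\delta/\theta)$. For the last assertion, divide the range of $\varrho$ into intervals of length $1/W$.
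\end{proof}

\section{Incidences of well-spaced lines}\label{sec:inc}
We write a nonhorizontal line in $\R^m\times\R$ as $l=(a,b)\in\R^{2m}$. Its point at height $\tau$ is $(l(\tau),\tau)$, where $l(\tau)=a+\tau b$, and we call $b$ its \emph{slope}. The \emph{energy at scale $1/W$} of a finite family of lines, with repetitions allowed, is the number of ordered pairs with $|l-l'|\le1/W$. It is comparable to $\sum n_k^2$, where $n_k$ is the number of lines in the $k$-th cube of a grid of side $1/W$.

Put
$$
k_\eta(a,b)=\int_\R e^{-\pi\tau^2-\pi|a+\tau b|^2/\eta^2}d\tau
=\frac{\eta}{\sqrt{\eta^2+|b|^2}}\,\max_\tau e^{-\pi\tau^2-\pi|a+\tau b|^2/\eta^2}.
$$
The maximum is nondecreasing in $\eta$, so
\begin{equation}\label{eq:k}
k_\eta(a,b)\le\sqrt2\,\frac{\eta}{\eta'}\,k_{\eta'}(a,b)\qquad\text{if }\eta\le\eta'\le|b|.
\end{equation}
For a family of lines, let $S(\alpha,\beta)=\sum_le^{-2\pi i(\alpha\cdot a+\beta\cdot b)}$ and define
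\begin{align}
J(\Delta,\eta)&=\sum_{l,l'}k_\eta(l-l')\,e^{-\pi|b-b'|^2/\Delta^2}\label{eq:J}\\
&=(\eta\Delta)^m\iint e^{-\pi\eta^2|\alpha|^2}k_{1/\Delta}(\beta,\alpha)\,|S(\alpha,\beta)|^2\,d\alpha\,d\beta.\label{eq:JF}
\end{align}
The second expression comes from Fourier inversion of the two Gaussians for each fixed $\tau$. Let $J^R(\Delta,\eta)$ be the part of \eqref{eq:JF} where $|\alpha|\ge R$.

The next lemma is a second-moment version, valid in all dimensions, of the estimate for well-spaced tubes in \cite{GSW}. The induction on scales is modeled on theirs.

\begin{lemma}\label{lem:J}
Let a family have energy $E$ at scale $1/W$, where $W\ge1$. For $0<\Delta\le1$, $0<\eta\le1/W$ and $\eps>0$,
\begin{align*}
J^W(\Delta,\eta)&\ll_\eps W^\eps E\,(1+W^m\Delta^{m-1}\eta),\\
J(\Delta,\eta)&\ll_\eps W^\eps E\,(1+W^m\Delta^{m-1}\eta+W^{2m}\Delta^m\eta^m).
\end{align*}
\end{lemma}

\begin{proof}
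Dilate $\R^{2m}$ by $W$. The energy is now taken at scale $1$, the frequency threshold is $1$, and the range is $\Delta\le W$, $\eta\le1$. We first prove four inequalities.

Group the lines into unit cubes and use $2n_kn_{k'}\le n_k^2+n_{k'}^2$ for each $\tau$. This gives, for all $\Delta,\eta>0$,
\begin{equation}\label{eq:J0}
J(\Delta,\eta)\ll E(1+\Delta)^m(1+\eta)^m.
\end{equation}
In particular the lemma holds when $\Delta\le1$.

Let $\eta\le\eta'\le1$. In \eqref{eq:J}, the pairs with $|b-b'|\le1$ contribute $O(J(1,1))=O(E)$. Applying \eqref{eq:k} to the other pairs gives
\begin{equation}\label{eq:J1}
J(\Delta,\eta)\le\sqrt2\,(\eta/\eta')J(\Delta,\eta')+O(E).
\end{equation}
Let $1\le\Delta'\le\Delta$. Applying \eqref{eq:k} in \eqref{eq:JF} gives
\begin{equation}\label{eq:J2}
J^{1/\Delta'}(\Delta,\eta)\le\sqrt2\,(\Delta/\Delta')^{m-1}J(\Delta',\eta).
\end{equation}
For $|\alpha|\le1/\Delta'$ we have $1\ll e^{-\pi\Delta'^2|\alpha|^2}$, so by \eqref{eq:J0},
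\begin{equation}\label{eq:J3}
J(\Delta,\eta)-J^{1/\Delta'}(\Delta,\eta)\ll(\eta/\Delta')^mJ(\Delta,\Delta')\ll E\Delta^m\eta^m.
\end{equation}

For $\Delta\ge1$ put
$$
\eta_\Delta=\Delta^{-1/(m-1)},\qquad G(\Delta)=\frac{J(\Delta,\eta_\Delta)}{\Delta^{m-1}\eta_\Delta}.
$$
Note that $\Delta^m\eta_\Delta^m=\Delta^{m-1}\eta_\Delta\ge1$. Fix $D>1$. For $\Delta\ge D$, apply \eqref{eq:J2} and \eqref{eq:J3} with $\Delta'=\Delta/D$, and then \eqref{eq:J1} with $\eta'=\eta_{\Delta'}$. The result is
$$
G(\Delta)\le2G(\Delta/D)+O_D(E).
$$
By \eqref{eq:J0}, $G\ll_DE$ on $[1,D]$. Taking $D=2^{1/\eps}$ and iterating, we get $G(\Delta)\ll_\eps\Delta^\eps E$.

If $\eta\le\eta_\Delta$, both claims now follow from \eqref{eq:J1} with $\eta'=\eta_\Delta$. Otherwise $\eta=\eta_{\Delta'}$ for some $\Delta'\in[1,\Delta]$. In this case they follow from \eqref{eq:J2} and \eqref{eq:J3}, since $J^1\le J^{1/\Delta'}$.
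\end{proof}

In our application the line attached to $h$ depends weakly on its partner $c$. The following proposition allows for this.

\begin{proposition}\label{prop:inc}
Let $\cP_1,\cP_2$ be sets of size at most $e^{O(L)}$, indexing lines $l_h=(a_h,b_h)$ and $l_c=(a_c,b_c)$ of norm at most $1$. Let $W_1,W_2\ge1$, and let $E_i$ be the energy of the $i$-th family at scale $1/W_i$. Let $e^{-O(L)}\le\eta\le\Lambda$, put $\Delta=\eta/\Lambda$, and suppose that
\begin{equation}\label{eq:params}
\Lambda\le1/W_1,\qquad\eta\le1/W_2,\qquad\max\{\Lambda,1/W_2\}\le\Delta,\qquad W_2^m\Delta^{m-1}\eta\ge1.
\end{equation}
Let $\cI\subset\cP_1\times\cP_2$, and assume the following.
\begin{enumerate}[label=(\alph*)]
\item Each $(h,c)\in\cI$ comes with lines $l^1=l_h+O(\Lambda)$ and $l^2=l_c+O(\eta)$ that meet at a point $(y,\tau)$ with $|\tau|\le1$.
\item Any two pairs in $\cI$ with the same $h$ satisfy $|l^1-\tilde l^1|\ll\Lambda|l^2-\tilde l^2|$.
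\item $\cP_2$ is partitioned into classes with weights $\omega_i$, where $\sum_i\omega_i\la W_2^m$. For $|\tau|\le2$, a ball of radius $1/W_2$ contains $l_c(\tau)$ for $O(\omega_i)$ members $c$ of the $i$-th class. Moreover, for $c,c'$ in one class and $|\tau|\le2$,
$$
|b_c-b_{c'}|\ll|l_c(\tau)-l_{c'}(\tau)|+1/W_2.
$$
\end{enumerate}
If $\Lambda$ is small enough in terms of the implied constants, then
$$
|\cI|\la|\cP_1|\,W_2^{2m}\eta^{m-1}+\Bigl(E_1E_2W_2^m\bigl(\eta^{-1}+W_1^m+W_1^{2m}\Lambda^{m-1}\bigr)\Bigr)^{1/2}.
$$
\end{proposition}

\begin{proof}
Write $J_i$ and $S_i$ for the quantities attached to the $i$-th family.

\emph{Step 1: smoothing the second family.} Put
$$
F(y,\tau;b)=\sum_{c\in\cP_2}e^{-\pi|y-l_c(\tau)|^2/\eta^2-\pi|b-b_c|^2/\Delta^2}.
$$
Fix a smooth compactly supported $\psi\colon\R^m\to[0,1]$ equal to $1$ on the unit ball. Define $F^{\rm lo}$ by applying the Fourier multiplier $\psi(\alpha/W_2)$ in the variable $y$, and put $F^{\rm hi}=F-F^{\rm lo}$.

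For $b\in\R^m$, a \emph{$b$-cell} is a set of the form
$$
\{(y,\tau):y-\tau b\in\eta(k+[0,1)^m),\ \tau\in\Lambda(k'+[0,1))\},\qquad k\in\Z^m,\ k'\in\Z,
$$
that meets the slab $|\tau|\le1$. We claim that
\begin{equation}\label{eq:sob}
\int_{\R^m}\sum_{b\text{-cells }U}\sup_U|F^{\rm hi}(\,\cdot\,;b)|^2\,db\ll\frac{\Delta^m}{\Lambda}J_2^{W_2}(\Delta,\eta).
\end{equation}
Apply the one-dimensional Sobolev inequality along each edge direction of $U$. It bounds the squared supremum by $O(1/(\eta^m\Lambda))$ times a sum of squared $L^2(U)$ norms. These are the norms of the functions obtained from $F^{\rm hi}$ by applying each of $\eta\partial_{y_1},\dots,\eta\partial_{y_m}$ and $\Lambda(\partial_\tau+b\cdot\nabla_y)$ at most once. Direct differentiation gives
$$
\Lambda(\partial_\tau+b\cdot\nabla_y)F=-\frac1{2\pi}(\Delta\nabla_b)\cdot(\eta\nabla_y)F,
$$
and the same identity holds for $F^{\rm hi}$. So all these operators act as polynomials in $\eta\nabla_y$ and $\Delta\nabla_b$. The Fourier transform of $F$ in $(y,b)$ is
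$$
(\eta\Delta)^me^{-\pi\eta^2|\alpha|^2-\pi\Delta^2|\beta|^2}S_2(\alpha,\beta+\tau\alpha).
$$
After squaring, one copy of the Gaussian absorbs the polynomials. Plancherel's theorem and integration over $|\tau|\le2$ then give \eqref{eq:sob}.

Cover the unit ball of slopes by $\asymp\Delta^{-m}$ disjoint cubes $Q$ of side $\Delta$. Choose $b_Q\in Q$ at which the integrand of \eqref{eq:sob} is at most its mean over $Q$. From now on the cells paired with $Q$ are the $b_Q$-cells. By Lemma~\ref{lem:J} and \eqref{eq:params},
\begin{equation}\label{eq:high}
\sum_{Q,U}\sup_U|F^{\rm hi}(\,\cdot\,;b_Q)|^2\la E_2W_2^m\Delta^m.
\end{equation}

\emph{Step 2: visits.} If $(h,c)\in\cI$ and $b_c\in Q$, call the point $(y,\tau)$ in (a) a \emph{$Q$-point} of $h$. Any two $Q$-points of $h$ satisfy
$$
|l^2-\tilde l^2|\ll\Delta+|\tau-\tilde\tau|+|y-\tilde y|\ll\Delta+|\tau-\tilde\tau|+|l^1-\tilde l^1|.
$$
As $\Lambda$ is small, (b) gives $|l^1-\tilde l^1|\ll\eta+\Lambda|\tau-\tilde\tau|$. Therefore
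\begin{equation}\label{eq:straight}
y-\tilde y=(\tau-\tilde\tau)b_h+O(\eta+\Lambda|\tau-\tilde\tau|).
\end{equation}
In particular, the $Q$-points of $h$ with $\tau$ in an interval of length $\eta$ lie in $O(1)$ cells.

Call $(h,Q,U)$ a \emph{visit} if the cell $U$ contains a $Q$-point of $h$, and mark one such point $(y,\tau)$ for each visit. Every $c$ that gives rise to this visit has $|y-l_c(\tau)|\ll\eta+\Lambda\Delta\ll\eta$. Hence
\begin{equation}\label{eq:visits}
|\cI|\ll\sum_{\rm visits}F(y,\tau;b_Q).
\end{equation}

\emph{Step 3: low frequencies.} Since $\eta\le1/W_2$, for every $N$ we have
$$
|F^{\rm lo}(y,\tau;b)|\ll_N(\eta W_2)^m\sum_c\bigl(1+W_2|y-l_c(\tau)|\bigr)^{-N}e^{-\pi|b-b_c|^2/\Delta^2}.
$$
Put $R=e^{\eps L}$. Taking $N$ large, we may discard the terms with $|y-l_c(\tau)|>R/W_2$ or $|b-b_c|>R\Delta$.

Fix $h$, a height $\tau_0\in\eta\Z\cap[-2,2]$, and the $i$-th class in (c). Consider the visits of $h$ whose marked points have $|\tau-\tau_0|\le\eta$. There are $O(1)$ of them for each $Q$. In every remaining term,
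$$
|l_c(\tau_0)-l_h(\tau_0)|\ll\Lambda+R/W_2\ll R\Delta.
$$
By (c), the slopes $b_c$ in these terms lie in one ball of radius $O(R\Delta)$. So only $O(R^m)$ cubes $Q$ occur, and each occurs with $O(R^m\omega_i)$ elements $c$. Summing over $i$, $\tau_0$ and $h$, we find that $F^{\rm lo}$ contributes $\la|\cP_1|W_2^{2m}\eta^{m-1}$ to \eqref{eq:visits}.

\emph{Step 4: high frequencies.} Let $n(Q,U)$ be the number of $h$ for which $(h,Q,U)$ is a visit. By \eqref{eq:high} and Cauchy--Schwarz, it remains to prove
\begin{equation}\label{eq:n2}
\Delta^m\sum_{Q,U}n(Q,U)^2\la E_1\bigl(\eta^{-1}+W_1^m+W_1^{2m}\Lambda^{m-1}\bigr).
\end{equation}
Fix $h,h'\in\cP_1$, possibly equal, and put $\phi=|b_h-b_{h'}|+\Lambda$. Let $N_Q$ be the number of $b_Q$-cells that both visit. If $\tau$ is the height of a $Q$-point of $h$ in such a cell, then
\begin{equation}\label{eq:near}
|l_h(\tau)-l_{h'}(\tau)|\ll\Lambda,\qquad|\tau|\le1.
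\end{equation}
These heights lie in an interval of length $O(\Lambda/\phi)$. By Step 2, $N_Q\ll1/(\phi\Delta)$.

We improve this on average when $\phi\ge C\Delta$, for a large constant $C$. Let $r_Q$ be the distance from $b_Q$ to the line through $b_h$ and $b_{h'}$. Take two cells visited by both elements. Let $\sigma$ be the difference of the heights of the two marked points of $h$, and define $\sigma'$ likewise for $h'$. Then $\sigma'=\sigma+O(\Lambda)$. By \eqref{eq:straight} and $\Lambda^2\le\eta$,
$$
\sigma(b_h-b_Q)=\sigma'(b_{h'}-b_Q)+O(\eta+\Lambda|\sigma|).
$$
Taking the wedge product with $b_{h'}-b_Q$ gives $|\sigma|\phi r_Q\ll\eta+\Lambda|\sigma|$. If $\phi r_Q\ge C\Delta$, it follows that $|\sigma|\ll\eta/(\phi r_Q)$, and so $N_Q\ll1/(\phi r_Q)$. Since $m\ge2$, the proportion of cubes with $r_Q\le r$ is $O(r)$ for $r\gg\Delta$. Thus
$$
\Delta^m\sum_QN_Q\ll\frac{\Delta}{\phi}\cdot\frac1{\phi\Delta}+\frac{\log(2/\Delta)}{\phi}\la\frac1{\phi^2}.
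$$
For every $\phi$, therefore, $\Delta^m\sum_QN_Q\la1/(\phi(\phi+\Delta))$.

A pair satisfying \eqref{eq:near} contributes $\gg\Lambda/\phi$ to $J_1(\phi_0,\Lambda)$, where $\phi_0\in[\Lambda,1]$ is a dyadic number comparable to $\phi$. Hence the left side of \eqref{eq:n2} is
$$
\la\sum_{\phi_0}\frac{J_1(\phi_0,\Lambda)}{\Lambda(\phi_0+\Delta)}.
$$
The second bound of Lemma~\ref{lem:J} now gives \eqref{eq:n2}.
\end{proof}

\section{Counting nonsimple closed geodesics}\label{sec:count}
We sort crossings by position, by the lengths of the two loops, and by angle.

Every closed geodesic meets the thick part, so the point $x$ of a crossing has depth at most $L$. Hence there is a list of $O(L)$ points $p$ such that every crossing is conjugate to one with $d(x,p)=O(1)$ for some $p$ in the list. By \eqref{eq:short} and the triviality of centralizers, it then has $\gg w(p)$ such conjugates with distinct pairs $(h,c)$.

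From now on $t\le s$ denote the integer parts of the two loop lengths. Fix $p$, $t$, $s$ and an integer $0\le j\le t/2$, and put
$$
T=t+s\le L,\qquad W_1=e^{t/2},\qquad W_2=e^{s/2},\qquad\theta=e^{-j}.
$$
Let $\cI$ be the set of pairs $(h,c)$ that belong to a crossing with these values of $t$ and $s$, with $d(x,p)=O(1)$, and with $\max\{\vartheta,1/W_1\}\asymp\theta$. Choose one such crossing for each pair. There are $O(L^4)$ sets $\cI$, so it suffices to prove
\begin{equation}\label{eq:goal}
|\cI|\la w(p)e^{\rho_dT}.
\end{equation}
By Lemma~\ref{lem:ends}(i), both $|h_+-h_-|$ and $|c_+-c_-|$ are $O(\theta)$. Thus Lemma~\ref{lem:caps} applies to $h$ with $r=t$ and to $c$ with $r=s$.

The first estimate is a packing bound, close in spirit to the volume estimates of \cite{LM}.

\begin{lemma}\label{lem:packing}
We have $|\cI|\la w(p)\,\theta^mW_1^{2m}W_2^{m+1}$.
\end{lemma}

\begin{proof}
Put $\delta=1/W_2$. Fix $h$ and a cap $B$ at scale $\delta$. We claim that the points $c_-$, for $(h,c)\in\cI$ with $c_+\in B$, lie in $O(1/\delta)$ caps. We may assume that $\delta$ is small.

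Use the upper half-space with $p=(0,1)$ and the center of $B$ at infinity. Let $Z$ be the set of points $x$ within $O(1)$ of $p$ for which the ray from $h^{-1}x$ through $x$ ends within visual distance $O(\delta)$ of infinity. With suitable constants, $Z$ contains the points $x$ of all the crossings in question.

For $x=(u,y)\in Z$, write $h^{-1}x=(u^*,y^*)$. The ray is vertical or lies on a semicircle of radius $\gg1/\delta$, and it is rising at $x$. Hence $y^*<y$ and $|u-u^*|\ll\delta(y-y^*)$. Let $(\tilde u,y)$ be another point of $Z$ at the same height. Since $h$ is an isometry, \eqref{eq:dist} gives
$$
|u^*-\tilde u^*|\le\frac{\sqrt{y^*\tilde y^*}}{y}|u-\tilde u|\le\frac{y^*+\tilde y^*}{2y}|u-\tilde u|.
$$
By the triangle inequality,
$$
\frac{2y-y^*-\tilde y^*}{2y}\,|u-\tilde u|\ll\delta\,(2y-y^*-\tilde y^*).
$$
So every horizontal slice of $Z$ has diameter $O(\delta)$.

The sets $Z$ belong to a single semialgebraic family. By definable choice and the monotonicity theorem \cite[Chapters 3 and 6]{vdD}, we can choose a point in each nonempty slice so that the chosen points form $O(1)$ points and arcs, each arc monotone in every coordinate. These arcs have bounded length. Thus $Z$ is covered by $O(1/\delta)$ balls of radius $\delta$.

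For the crossings in question, $\xi_3$ varies by $O(\delta)$, and so does $\xi_1$ by Lemma~\ref{lem:ends}(iii). The point $\xi_4$ is the other end of the geodesic from $\xi_1$ through $x$. It therefore varies by $O(\delta)$ as $x$ ranges over one of the balls. Lemma~\ref{lem:ends}(i) now gives the claim.

By the claim and Lemma~\ref{lem:caps}(i), each $h$ has $\la W_2^{m+1}$ loxodromic partners $c$. The same lemma shows that there are $\la\theta^mW_1^{2m}$ loxodromic $h$. Since $\theta\ge1/W_1$, Lemma~\ref{lem:caps}(ii) gives the same two bounds for parabolic elements, with an extra factor $w(p)$ for those preserving a horoball that contains $p$. As $hc$ is loxodromic, at most one of $h$ and $c$ preserves that horoball.
\end{proof}

Put
$$
\lambda=\frac25\quad\text{if }m=2,\qquad\lambda=\frac{m}{4(m-1)}\quad\text{if }m\ge3.
$$
Then
\begin{equation}\label{eq:lambda}
\rho_d=m-(m-1)\lambda,\qquad\lambda\le\frac25,\qquad(m-1)\lambda\le\frac m4,\qquad(3m-1)\lambda\le m.
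\end{equation}

\begin{lemma}\label{lem:balanced}
Put $D=\lambda T-s/2$. If $T$ is sufficiently large and $mj<(m-1)D$, then $|\cI|\la e^{\rho_dT}$.
\end{lemma}

\begin{proof}
We apply Proposition~\ref{prop:inc} with
$$
\eta=e^{-\lambda T},\qquad\Lambda=\max\{\eta,e^{-t}\theta^{-2}\}.
$$

\emph{The parameters.} Since $s\ge T/2$, we have $j\le\frac{m-1}{m}(\lambda-\frac14)T\le T/12$. Also $j\le D$ and $t=(1-2\lambda)T+2D\ge T/5+2D$. Therefore
\begin{equation}\label{eq:num}
t-2j\ge T/5,\qquad t-2j\ge2D,\qquad t\ge4j,\qquad s-j\ge\lambda T.
\end{equation}
It follows that $\eta W_2=e^{-D}\le1$ and $\Lambda\le1/W_1$, and that $\max\{\Lambda,1/W_2\}\le\eta^{1/2}\le\Delta$. Moreover $\Lambda\le e^{-2D}$, so
$$
W_2^m\Delta^{m-1}\eta\ge W_2^2\Delta\eta=e^{-2D}/\Lambda\ge1.
$$
Thus \eqref{eq:params} holds, and $\Lambda\le e^{-T/5}$ is small.

By \eqref{eq:num}, $\theta W_1$ is large. Hence $\vartheta$, $|h_+-h_-|$ and $|c_+-c_-|$ are all comparable to $\theta$. By Lemma~\ref{lem:caps}(ii), $h$ and $c$ are loxodromic.

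\emph{The lines.} Let $l^1,l^2,l_h,l_c$ be the projective lines $\xi_1\xi_2$, $\xi_3\xi_4$, $h_+h_-$ and $c_+c_-$. By Lemma~\ref{lem:ends}(ii) and compactness, we may divide $\cI$ into $O(1)$ parts and treat each part in one of finitely many affine charts $\R^m\times\R$, in such a way that:
\begin{itemize}
\item the region $\Omega=\{|y|\le3,\ |\tau|\le2\}$ is disjoint from the closed Klein ball;
\item $l^1$ and $l^2$ have norm at most $1/2$ and meet at a height $|\tau|\le1$;
\item the chord from $\xi_4$ to $\xi_3$ orients $l^2$ in the same way, relative to $\tau$, for all pairs in the part.
\end{itemize}
Indeed, for one configuration we can center a chart at the meeting point with neither line horizontal and then rescale it. That chart also serves for all nearby configurations.

Replace $\cI$ by one part, and let $\cP_1,\cP_2$ be its two projections. Lemmas~\ref{lem:ends} and~\ref{lem:chords} give
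$$
|l^1-l_h|\ll e^{-t}/\theta\le\Lambda,\qquad|l^2-l_c|\ll e^{-s}/\theta\le\eta.
$$
For two pairs with the same $h$, they give $|l^1-\tilde l^1|\ll e^{-t}\theta^{-2}|l^2-\tilde l^2|$. This proves (a) and (b).

For (c), sort $\cP_2$ by the cap $B$ at scale $1/W_2$ that contains $c_+$. Give this class the weight $\max_{B'}\nu(B,B')$. The weights sum to $\la W_2^m$ by Lemma~\ref{lem:caps}. For $|\tau|\le2$, the point $(l_c(\tau),\tau)\in\Omega$ is represented by a bounded unit spacelike vector $n$. The Lorentzian reflection in $n^\perp$ exchanges $c_+$ and $c_-$. So both $c_-$ and $l_c$ are uniformly Lipschitz functions of $c_+$ and this point. The two assertions in (c) follow.

Finally, by Lemma~\ref{lem:chords}, the lines in a cube of side $1/W_i$ come from $O(1/\theta)$ products of caps. Cauchy--Schwarz and Lemma~\ref{lem:caps} give
$$
E_i\la\theta^{m-1}W_i^{2m},\qquad|\cP_1|\la W_1^{2m}.
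$$

\emph{The estimate.} We have $\theta^2\Lambda\le\eta+e^{-t}$, so Proposition~\ref{prop:inc} yields
$$
|\cI|\la e^{mT}\eta^{m-1}+e^{mT/2}\Bigl(e^{ms/2}\eta^{-1}+e^{mT/2}+e^{ms/2+t}+e^{mT-ms/2}\eta^{m-1}\Bigr)^{1/2}.
$$
Each of the four terms in parentheses is at most $e^{mT}\eta^{2(m-1)}$, by \eqref{eq:lambda}. For the first, use $s/2\le\lambda T$ and $(3m-1)\lambda\le m$. The third is at most the second, and for the second use $(m-1)\lambda\le m/4$. For the fourth, use the same inequality and $s\ge T/2$. Hence $|\cI|\la e^{mT}\eta^{m-1}=e^{\rho_dT}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
With $D$ as in Lemma~\ref{lem:balanced}, the bound in Lemma~\ref{lem:packing} equals
$$
w(p)\,e^{\rho_dT+(m-1)D-mj}.
$$
This proves \eqref{eq:goal} when $mj\ge(m-1)D$, and also when $T$ is bounded. Lemma~\ref{lem:balanced} covers the remaining case.
\end{proof}

\section{Nonsimple closed geodesics in arithmetic $3$-manifolds}\label{sec:arith}
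Let $\Gamma<\mathrm{PSL}_2(\C)$ be a torsion-free arithmetic lattice. By a \emph{trace} we mean the trace of a lift to $\mathrm{SL}_2(\C)$ of an element of $\Gamma$. No trace is zero. We use the following standard facts; see \cite[Chapters 3, 8 and 11]{MR} and \cite{Bor}.

The invariant trace field $K\subset\C$ has exactly one complex place. The invariant quaternion algebra $A\subset M_2(\C)$ is ramified at all real places of $K$. For a lift $f$ of an element of $\Gamma$, we have $\tr(f)f=f^2+1\in A$, so $\Gamma\subset A^\times/K^\times$. All traces are algebraic integers in one number field $F\supset K$, which we take to be Galois over $\mathbb Q$. The square of a trace lies in $K$, and its image at each real place lies in $[0,4]$. For each finite prime $\fp$ of $K$ at which $A$ splits, $\Gamma$ fixes a vertex or an edge midpoint $o_\fp$ of the Bruhat--Tits tree. These points can be chosen so that $\Gamma$ has finite index in their common stabilizer $\Gamma^*\subset A^\times/K^\times$.

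Lift the elements $h,c$ of a crossing to $\mathrm{SL}_2(\C)$. In this section we write
$$
x=\tr h,\quad y=\tr c,\quad z=\tr(hc),\quad\kappa=-\det(hc-ch)=x^2+y^2+z^2-xyz-4.
$$
Since $\kappa+2$ is the trace of a commutator, $\kappa\in\mathcal O_K$.

Move the crossing point to the fixed point of $\mathrm{SU}(2)$, and identify tangent vectors there with traceless Hermitian matrices, so that $|v|^2=-\det v$. For one choice of square root, $2hc=z+\sqrt{z^2-4}\,v$ and $2ch=z+\sqrt{z^2-4}\,v'$. Hence
\begin{equation}\label{eq:real}
\frac{\kappa}{z^2-4}=\frac{|v-v'|^2}{4}\in(0,1).
\end{equation}
This is a form of the real cross ratio condition of \cite{CR}.

Put $Z=2e^{L/2}$. An element that moves some point a distance $r$ has trace of modulus at most $2e^{r/2}$. After dividing the crossings into $O(L)$ groups, we may therefore assume that
\begin{equation}\label{eq:XYZ}
|x|\le X,\qquad|y|\le Y,\qquad|z|\le Z,\qquad\text{where }1\le X\le Y\text{ and }XY\ll Z.
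\end{equation}
Call a triple of traces \emph{admissible} if it satisfies \eqref{eq:real} and \eqref{eq:XYZ}.

We need the divisor bound in the following form. Call an algebraic integer \emph{moderate} if all its conjugates have modulus at most $e^{O(L)}$. In a number field of bounded degree, a nonzero moderate integer has $\la1$ ideal divisors and $\la1$ moderate divisors, uniformly in the field. The first assertion follows from the divisor bound for its norm. For the second, the conjugates of a nonzero moderate integer have moduli between $e^{-O(L)}$ and $e^{O(L)}$, so there are $O(L^{O(1)})$ choices for their dyadic sizes. Two generators of one ideal with the same dyadic sizes differ by a unit of bounded degree with bounded conjugates, and there are $O(1)$ such units.

\begin{lemma}\label{lem:third}
If $x^2\ne y^2$, there are $\la1$ admissible triples $(x,y,z)$ with $z^2\notin\R$.
\end{lemma}

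\begin{proof}
Put $\zeta=z^2-4$ and $\mu=(x^2-y^2)^2\ne0$. In $\mathcal O_F$, the ideal $\mathfrak w=(\zeta)/\gcd(\zeta,\bar\zeta)$ is coprime to $\bar{\mathfrak w}$. By \eqref{eq:real} we have $\kappa\bar\zeta=\bar\kappa\zeta$, so $\mathfrak w\mid\kappa$. The identity
$$
\mu=(\kappa-\zeta)(x^2+y^2+xyz)+x^2y^2\zeta
$$
shows that $\mathfrak w\mid\mu$.

The number $\omega=\zeta/\bar\zeta$ generates $\mathfrak w/\bar{\mathfrak w}$, and $\omega\ne1$. Thus $\omega\bar\mu$ is a moderate divisor of $\mu\bar\mu$, which leaves $\la1$ choices for $\omega$. For each choice,
$$
\bar\mu(z+\sqrt\omega\,\bar z)\cdot\bar\mu(z-\sqrt\omega\,\bar z)=4\bar\mu^2(1-\omega)\ne0.
$$
The two factors on the left are moderate integers of $F(\sqrt\omega)$. There are $\la1$ choices for them, and their sum determines $z$.
\end{proof}

Next we bound the number of pairs $(h,c)$ with given traces.

\begin{lemma}\label{lem:mult}
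Suppose that the admissible triple $(x,y,z)$ comes from a crossing. There is an ideal $\fq\subset\mathcal O_K$ with $N\fq\ll Z$ such that $\fq^2$ divides $x^2-4$, $y^2-4$ and $z^2-4$, and such that the pairs with these traces form $\la N\fq$ conjugacy classes under $\Gamma$.
\end{lemma}

\begin{proof}
Fix one pair $(h,c)$ with these traces. Since $\kappa\ne0$, it is irreducible, and any other such pair is $\beta^{-1}(h,c)\beta$ for some $\beta\in\mathrm{PGL}_2(\C)$. The elements $xh$ and $yc$ generate $A$ over $K$, and so do their conjugates by $\beta$. By the Skolem--Noether theorem, $\beta\in A^\times/K^\times$.

Both $h$ and $c$ fix every point $\beta o_\fp$. These points determine $\beta\Gamma^*$, and hence determine the conjugacy class of the other pair up to $O(1)$ choices. It remains to count, in each tree, the common fixed points of the same type as $o_\fp$. If no vertex is fixed, there is only one fixed point. Otherwise there are at most as many fixed edge midpoints as fixed vertices, so we count the latter.

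Rescale $h$ and $c$ to lie in $\mathrm{GL}_2(K_\fp)$ with unit determinants. Their fixed vertices are the maximal orders containing the full-rank order that they generate. By \cite{Tu,AC}, the maximal orders containing a full-rank order of $M_2(K_\fp)$ form the $i$-neighborhood of a path of length $k$, for some integers $i,k\ge0$. This neighborhood has at most $3(k+1)N\fp^{\,i}$ vertices.

At each vertex of the path, $h$ and $c$ fix the ball of radius $i$, so they are scalar modulo $\fp^i$. Thus $h=h_0+\varpi^ih_1$ and $c=c_0+\varpi^ic_1$, where $\varpi$ is a uniformizer, $h_0$ and $c_0$ are scalars, and $h_1$ and $c_1$ preserve every lattice on the path. It follows that $\fp^{2i}$ divides the discriminants of $h$, $c$ and $hc$. Up to units, these are $x^2-4$, $y^2-4$ and $z^2-4$. In a suitable basis $h_1$ and $c_1$ are upper triangular modulo $\fp^k$, so $\fp^{4i+k}\mid\kappa$. In particular, if $\fp\nmid\kappa$ there is only one fixed vertex.

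Let $\fq$ be the product of the ideals $\fp^i$. The number of classes is
$$
\ll N\fq\prod_{\fp\mid\kappa}3(\operatorname{ord}_\fp\kappa+1)\la N\fq.
$$
Finally, $\kappa$ is bounded at the real places, so $(N\fq)^4\le|N_{K/\mathbb Q}\kappa|\ll|\kappa|^2\ll Z^4$ by \eqref{eq:real}.
\end{proof}

The last ingredient is a congruence version of the bounded clustering of arithmetic traces; compare \cite{LS}.

\begin{lemma}\label{lem:sep}
Let $Q=N\fq\ll Z$. The traces $x$ with $\fq^2\mid x^2-4$ form a union of $\la1$ subsets of $\C$, in each of which distinct points are at distance $\gg Q$.
\end{lemma}

\begin{proof}
Sort these traces by the $K$-line $xK$ and by the ideal $\mathfrak a=\gcd(\fq^2,x-2)$ of $\mathcal O_F$. The line is determined by the subfield $K(x)$ of $F$, so there are $\la1$ subsets.

Let $x\ne x'$ lie in one subset. The ideal $\mathfrak b=\fq^2/\mathfrak a$ divides $x+2$ and $x'+2$. Hence both $\mathfrak a$ and $\mathfrak b$ divide $x-x'$, while $\gcd(\mathfrak a,\mathfrak b)$ divides $4$. So $16(x-x')^2$ is a nonzero element of $\fq^4\subset\mathcal O_K$. It is bounded at the real places, and taking norms gives $Q^4\ll|x-x'|^4$.
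\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arith}]
Fix $\fq$ with $Q=N\fq\ll Z$. We count the admissible triples for which $\fq^2$ divides $x^2-4$, $y^2-4$ and $z^2-4$. Write $[R]=1+R/Q$. By Lemma~\ref{lem:sep}, each trace has $\la[R]^2$ possible values in a disc of radius $R$, and $\la[R]$ possible values on a segment of length $R$. There are three cases.

If $x^2\ne y^2$ and $z^2\notin\R$, Lemma~\ref{lem:third} gives $\la[X]^2[Y]^2$ triples.

If $y=\pm x$, then $\kappa/(z^2-4)=1-x^2/(2\pm z)$. By \eqref{eq:real}, $z$ lies on a real line determined by $x$ and the sign. This gives $\la[X]^2[Z]$ triples.

If $z^2\in\R$, then $z\in\R\epsilon$ with $\epsilon\in\{1,\sqrt{-1}\}$, and \eqref{eq:real} implies that $x^2+y^2-xyz$ is real. When $xy\epsilon\notin\R$, this determines $z$, and we get $\la[X]^2[Y]^2$ triples. Otherwise $x^2+y^2$ and $x^2y^2$ are real, so $x^2$ and $y^2$ are either both real or complex conjugate. These two possibilities give $\la[X][Y][Z]$ and $\la[X]^2[Z]$ triples.

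By \eqref{eq:XYZ}, $[X]^2\le[X][Y]\ll[Z]\ll Z/Q$. So there are $\la(Z/Q)^2$ triples in every case. By Lemma~\ref{lem:mult},
$$
\Nns(L)\la\sum_{N\fq\ll Z}N\fq\Bigl(\frac{Z}{N\fq}\Bigr)^2\la Z^2\ll e^L.
$$
\end{proof}

\section{Lower bounds}\label{sec:lower}
We use the following consequence of the equidistribution of lattice points \cite[Th\'eor\`eme 4.1.1]{Rob}. Let $U_+,U_-$ be nonempty open subsets of $\partial\mathbb H^k$ and let $p\in\mathbb H^k$. For large $R$, a lattice in $\operatorname{Isom}(\mathbb H^k)$ contains $\gg e^{(k-1)R}$ elements $f$ with $d(p,fp)\le R$ and $f_\pm\in U_\pm$. If $U_\pm$ are small neighborhoods of the two ends of a geodesic $\mathcal A$, then all but finitely many of these elements are loxodromic with axis close to $\mathcal A$.

We also note that a primitive closed geodesic of length $\ell\le L$ has $O(\ell)$ lifts meeting a fixed ball. Each lift is the axis of $O(L/\ell)$ elements of $\Gamma$ of translation length at most $L$. So each geodesic accounts for $O(L)$ such elements with axis close to $\mathcal A$.

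\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For (i), let $\Gamma_0<\Gamma$ act as a lattice on a totally geodesic plane. Choose a loxodromic $h\in\Gamma_0$ and a point $p$ of the plane off its axis. The geodesic $\mathcal A$ through $p$ and $hp$ crosses $h\mathcal A$ transversally. The same is true of all nearby geodesics in the plane. Hence $\gg e^L$ elements of $\Gamma_0$, with axes close to $\mathcal A$ and translation lengths at most $L$, represent nonsimple geodesics.

For (ii), let $\sigma$ be the reflection. Choose $p$ on its mirror, and a geodesic $\mathcal A$ that crosses the mirror at $p$, not orthogonally. For $h\in\Gamma$, the isometry $f=h\sigma$ satisfies $fp=hp$ and $f^{-1}p=\sigma h^{-1}p$. So there are $\gg e^{(d-1)L/2}$ loxodromic $f\in\Gamma\sigma$ with $d(p,fp)\le L/2$ and axis $A_f$ close to $\mathcal A$.

For each of them, $A_f$ and $\sigma A_f=h^{-1}A_f$ are distinct and meet on the mirror. Hence $f^2\in\Gamma$ represents a nonsimple geodesic of length at most $L$. If $f^2=f'^2$, then $f'f^{-1}\in\Gamma$ fixes the common axis pointwise, so $f=f'$. This proves the lower bound.

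For examples, take the integral isometry group of $x_1^2+\dots+x_d^2-\sqrt2\,x_{d+1}^2$ over $\Z[\sqrt2]$, acting on $\hs$. Let $\Gamma$ be a torsion-free principal congruence subgroup of odd level. It is cocompact, preserves orientation, and is normalized by the reflection $x_1\mapsto-x_1$.
\end{proof}

\subsection*{Further directions}
The main remaining question is whether $\Nns(L)\ll e^{((d-1)/2+\eps)L}$ for every $M$. The exponent $3/4$ is a limit for arguments that use only the spacing of the lines. Indeed, the $\asymp W^{2m}$ lines with bounded coordinates in $W^{-1}\Z^{2m}$ have $\gg W^{3m}$ intersecting pairs. A better general bound would have to show that the lines attached to a lattice cannot resemble such a grid.

\end{document}
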